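\documentclass[a4paper,11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\di}{\mathrm{d}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\intav}{\mathop{\rlap{$\,-$}\!\int}\nolimits}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{A sharp bi-Lipschitz stability theorem from $\RCD$ spaces to Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
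\maketitle

\begin{abstract}
Honda and Peng proved that an $\RCD(K,n)$ space which is $\delta$-Gromov-Hausdorff close to a closed Riemannian $n$-manifold is mapped onto it by a Lipschitz homeomorphism with H\"older continuous inverse. We prove that there is a bi-Lipschitz homeomorphism with constant $1+C\delta^{2/3}$, which can be taken to be a diffeomorphism if the space is smooth. The exponent $2/3$ is optimal in every dimension $n\ge2$. The main step is the construction of $(1+C\epsilon)$-bi-Lipschitz charts inside balls that are $\epsilon$-close to Euclidean ones. We also show that a non-collapsed $\RCD(0,n)$ space with asymptotic volume ratio at least $1-\delta$ is $(1+C\delta)$-bi-Lipschitz homeomorphic to $\R^n$ when $\delta$ is small.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{From topological to bi-Lipschitz stability}
Consider two compact spaces of the same dimension $n$, with curvature bounded below, which are Gromov-Hausdorff close. A stability theorem replaces a Gromov-Hausdorff approximation between them by a homeomorphism. For Alexandrov spaces this is due to Perelman. The homeomorphism is almost isometric when the limit is a Riemannian manifold \cite{BGP}, and Lebedeva \cite{L} has recently shown that it can always be chosen bi-Lipschitz.

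For Ricci curvature, let $(M^n,g)$ be a closed Riemannian manifold and let $(X,\dist,\meas)$ be an $\RCD(K,n)$ space sufficiently close to it. The intrinsic Reifenberg theorem of Cheeger-Colding \cite{CC} gives a bi-H\"older homeomorphism $F:X\to M^n$ (see \cite{KM}). Extending a result of Wang-Zhao \cite{WZ} for spheres, Honda-Peng \cite[Theorems 1.1 and 1.2]{HP} obtained, for any given $\epsilon>0$,
\begin{equation}\label{eq:HP}
(1-\epsilon)\dist(x,y)^{1+\epsilon}\le \dist_g(F(x),F(y))\le(1+\epsilon)\dist(x,y).
\end{equation}
Their map has bounded Laplacian, and they showed that no such map is bi-Lipschitz if $X$ has a singular point \cite[Proposition 5.1]{HP}. For general maps two questions remain.
\begin{enumerate}
\item[(Q1)] Is $X$ bi-Lipschitz homeomorphic to $M^n$, with constant close to $1$?
\item[(Q2)] If so, what is the best bound on the constant in terms of the Gromov-Hausdorff distance?
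\end{enumerate}
Even the local existence of bi-Lipschitz charts, asked for in \cite{CC}, was settled only recently. It is proved in the preprint \cite{O} of OpenAI that every regular point of a non-collapsed $\RCD(K,n)$ space has a neighborhood which is $L_n$-bi-Lipschitz to an open subset of $\R^n$, for some dimensional constant $L_n$. That result is local, and it does not give a constant close to $1$. In this paper we answer (Q1) and (Q2).

\subsection{Results}
We fix an integer $n\ge2$. A map is a \emph{$\delta$-approximation} if it changes distances by at most $\delta$ and has $\delta$-dense image. In the following statements $\delta_0,\epsilon_0,c,C$ are positive constants depending only on $n$.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$ be a closed connected Riemannian manifold with $|\sec|\le1$ and injectivity radius at least $1$. Let $(X,\dist,\meas)$ be an $\RCD(-1,n)$ space and let $\Phi:X\to M^n$ be a $\delta$-approximation, $0<\delta\le\delta_0$. Then the following hold.
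\begin{enumerate}
\item There is a homeomorphism $F:X\to M^n$ such that $\dist_g(F,\Phi)\le C\delta$ and
\begin{equation}\label{eq:main}
(1-C\delta^{2/3})\dist(x,y)\le\dist_g(F(x),F(y))\le(1+C\delta^{2/3})\dist(x,y),\quad\forall x,y\in X.
\end{equation}
\item If $(X,\dist)$ is a smooth Riemannian manifold, then $F$ can be taken to be a diffeomorphism.
\item The quantity $\delta^{2/3}$ in \eqref{eq:main} cannot be replaced by $o(\delta^{2/3})$, even if $M^n$ is a fixed flat torus.
\end{enumerate}
\end{theorem}

After rescaling, the theorem applies to every closed manifold and every $K$. Thus the H\"older loss in \eqref{eq:HP} is removed under the hypotheses of \cite[Theorem 1.1]{HP}. By the obstruction recalled above, $F$ cannot have bounded Laplacian in general.

For the local version, call a ball $B(p,r)$ \emph{$\epsilon$-flat} if there is a map $\phi:B(p,r)\to\R^n$ with $\phi(p)=0$ which changes distances by at most $\epsilon r$ and whose image comes within $\epsilon r$ of every point of $B(0,r)$. We call $\phi$ an \emph{$\epsilon$-flattening}.

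\begin{theorem}\label{thm:local}
Let $X$ be an $\RCD(-\epsilon,n)$ space, $0<\epsilon\le\epsilon_0$, and let $\phi$ be an $\epsilon$-flattening of $B(p,1)$. Then there is a $(1+C\epsilon)$-bi-Lipschitz map $F$ from $B(p,c)$ onto an open subset of $\R^n$ with $|F-\phi|\le C\epsilon$.
\end{theorem}

The target in Theorem \ref{thm:main} need not be smooth.

\begin{theorem}\label{thm:glue}
Let $X,Y$ be compact $\RCD(-\epsilon,n)$ spaces, $0<\epsilon\le\epsilon_0$, and assume that all unit balls of $Y$ are $\epsilon$-flat. Then every $\epsilon$-approximation $\Phi:X\to Y$ is within distance $C\epsilon$ of a $(1+C\epsilon)$-bi-Lipschitz homeomorphism.
\end{theorem}

In particular, let compact $\RCD(K,n)$ spaces $X_i$ converge to a compact non-collapsed $\RCD(K,n)$ space $Y$ without singular points. Small balls of $Y$ are uniformly flat \cite[Theorem 2.1]{HP}. Hence for large $i$ there are homeomorphisms $X_i\to Y$ whose bi-Lipschitz constants tend to $1$.

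Finally, we obtain bounds which are linear in the volume deficit. Flat cones show that this order is optimal.

\begin{theorem}\label{thm:volume}
Let $(X,\dist,\Hn)$ be an $\RCD(K,n)$ space, $p\in X$ and $0<\delta\le\delta_0$. Put $\Theta(r)=\Hn(B(p,r))/(\omega_nr^n)$.
\begin{enumerate}
\item If $\lim_{r\to0}\Theta(r)>1-\delta$, then a neighborhood of $p$ is $(1+C\delta)$-bi-Lipschitz homeomorphic to an open subset of $\R^n$.
\item If $K=0$ and $\lim_{r\to\infty}\Theta(r)\ge1-\delta$, then $X$ is $(1+C\delta)$-bi-Lipschitz homeomorphic to $\R^n$.
\end{enumerate}
\end{theorem}

So the constant $L_n$ of \cite{O} can be replaced by any number larger than $1$.

\subsection{Strategy of proof and organization of the paper}
In a harmonic chart $u$, the distance near $x$ at scale $r$ is described by a scalar product $h_{x,r}$ on $\R^n$, the inverse of an averaged Gram matrix of $u$. It may blow up as $r\to0$. We construct smooth maps $F_k$ whose pull-back metric is $(1+O(\epsilon))h_{x,2^{-k}}$, and let $F=\lim F_k\circ u$.

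Two ingredients of this plan are due to \cite{O}. The first is a two-point estimate: the Bochner mass of $u$ at scale $r$, evaluated on $u(y)-u(x)$, is bounded by defects at $x$ and $y$ which are summable over the scales. It has an antecedent in the sharp cone-splitting of Cheeger-Jiang-Naber \cite{CJN}. The second is the use of this estimate to sum the errors of corrections of the form $(\di F_k)^{-T}\alpha_k$, where the one-form $\alpha_k$ is built from quadratic forms and cut-off functions. We prove the versions that we need and use no result of \cite{O}.

In \cite{O} the corrections are prescribed by the Bochner masses, which recover $h_{x,r}$ up to a multiplicative constant. We prescribe the actual increments of $h_{x,r}$, and we cancel the quadratic error of each step in the later steps. These quantities are influenced by the Bochner masses at \emph{all larger} scales, with slowly decaying weights. The main analytic task is therefore to prove the two-point estimate for a maximal function of the masses. It rests on an identity between the Bochner mass and the radial derivative of $u$ (Lemma \ref{lem:identity}).

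Section \ref{sec:prelim} collects known facts. In section \ref{sec:harm} we find a harmonic chart whose errors are linear in the Gromov-Hausdorff distance. Section \ref{sec:osc} contains the two-point estimate, and section \ref{sec:chart} the construction of the charts. In section \ref{sec:glue} we glue them. At scale $r$ the error is $\delta/r+r^2$, and the choice $r=\delta^{1/3}$ gives Theorem \ref{thm:main}. Section \ref{sec:vol} proves Theorem \ref{thm:volume}.

\section{Preliminaries}\label{sec:prelim}
We use the following notation.
\begin{itemize}
\item $C$, and the constants implicit in $O(\cdot)$, depend only on $n$ and may change from line to line. $\Psi$ denotes a function of $\epsilon$ and $n$ which tends to $0$ with $\epsilon$.
\item Integrals are taken with respect to $\Hn$ unless another measure is shown, and $\intav$ denotes the average.
\item $\dist_x=\dist(x,\cdot)$, $\beta_x=\dist_x^2/2$ and $E_xf=\langle\nabla\beta_x,\nabla f\rangle$. Note that $|\nabla\beta_x|^2=2\beta_x$ a.e.
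\item For a symmetric bilinear form $S$ we write $S(v)=S(v,v)$. If $|S(v)|\le\|v\|^2$ for all $v$ and some norm, then $|S(v,w)|\le2\|v\|\|w\|$ by polarization.
\end{itemize}

Let $X$ be an $\RCD(-\epsilon,n)$ space with $\epsilon$ small. If $B(p,1)$ is $\epsilon$-flat, then the essential dimension is $n$ \cite{Ki}, so $\meas$ is a multiple of $\Hn$ \cite{BGHZ}. We always normalize $\meas=\Hn$. Moreover, by \cite{DG}, every ball $B(x,r)$ with $\dist(p,x),r\le1/4$ is $\Psi$-flat and has volume $(1\pm\Psi)\omega_nr^n$. Conversely, if $\meas=\Hn$ and $\Hn(B(p,2))\ge(1-\epsilon)\omega_n2^n$, then $B(p,1)$ is $\Psi$-flat. The Bishop and Bishop-Gromov inequalities hold, and almost every point is regular.

The next facts will be used only on such almost Euclidean balls $B=B(x,r)$, in an $\RCD(-\delta,n)$ space. The Laplacian is understood as a measure.
\begin{enumerate}
\item (Cut-off functions \cite{MN}) For $t<1$ there is a Lipschitz cut-off function supported in $B$ and equal to $1$ on $B(x,tr)$, whose Laplacian is bounded by $C(n,t)r^{-2}$.
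\item (Elliptic estimates \cite{BB,J}) The Dirichlet problem is solvable, and the comparison principle and the mean value inequality for subharmonic functions hold. If $\Delta f$ is constant on $B$, then
\[
\Lip(f|_{B(x,tr)})\le C(n,t)\Big(r^{-1}\intav_B|f|+r|\Delta f|\Big).
\]
Along a convergent sequence of spaces, locally uniformly bounded harmonic functions subconverge to a harmonic function, locally uniformly and strongly in $H^{1,2}_{\rm loc}$ \cite{AH}.
\item (Local Sobolev-to-Lipschitz property \cite{GV}) If $|\nabla f|\le1$ a.e.\ on $B$, then $f$ is $1$-Lipschitz on $B(x,r/4)$.
\item (Laplacian comparison \cite{G}) $\sigma_x:=n\Hn-\Delta\beta_x$ is a Radon measure, and $\sigma_x\ge-C\delta\dist_x^2\Hn$.
\item (Bochner inequality; see \cite{ZZ} for the local form) If $\Delta f$ is constant, then $|\nabla f|^2\in H^{1,2}_{\rm loc}$ and
\[
\gamma(f):=\tfrac12\Delta|\nabla f|^2+\Big(\delta|\nabla f|^2-\tfrac1n(\Delta f)^2\Big)\Hn
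\]
is a non-negative Radon measure. Since $\gamma$ is quadratic in $f$, its polarization satisfies $|\gamma(f,f')|(A)^2\le\gamma(f)(A)\,\gamma(f')(A)$ for Borel sets $A$.
\end{enumerate}

The following estimate is standard (cf.\ \cite{BG}).
\begin{lemma}\label{lem:L1}
If $f\in H^{1,2}_0(B)$ and $\Delta f$ is a finite measure on $B$, then
\[
\intav_B\big(r^{-2}|f|+r^{-1}|\nabla f|\big)\le Cr^{-n}|\Delta f|(B).
\]
\end{lemma}
\begin{proof}
Normalize $r=1$ and $|\Delta f|(B)=1$. Testing with the truncation of $f$ at height $k$ gives $\int_{\{|f|\le k\}}|\nabla f|^2\le k$. The Sobolev inequality then gives $\Hn(|f|>k)\le Ck^{-q}$ for some $q=q(n)>1$. Hence $\Hn(|\nabla f|>t)\le kt^{-2}+Ck^{-q}\le Ct^{-2q/(q+1)}$, where we chose $k=t^{2/(q+1)}$. Both distribution functions are integrable.
\end{proof}

We also need the transformation theorem of \cite{CJN,BNS}, in the form given by \cite[Proposition 3.7 and Corollary 4.8]{HP}.
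\begin{theorem}\label{thm:transf}
Let $X$ be an $\RCD(-\epsilon,n)$ space and let $B(p,4)$ be $\epsilon$-flat. Let $u:B(p,4)\to\R^n$ be harmonic with $\intav_{B(p,4)}|\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij}|\le\epsilon$. If $\epsilon$ is small, then $u|_{B(p,1)}$ is a homeomorphism onto an open set. Moreover, for $x\in B(p,1/2)$ and $t\le1/2$ there is an invertible matrix $T$ such that $\tilde u=Tu$ changes distances in $B(x,t)$ by at most $\Psi t$ and satisfies $\intav_{B(x,t)}|\langle\nabla\tilde u_i,\nabla\tilde u_j\rangle-\delta_{ij}|\le\Psi$.
\end{theorem}

Finally, let $f$ be a continuous open map into $\R^n$, defined near $\overline{B(x,t)}$, and let $\|\cdot\|$ be any norm. By connectedness,
\begin{equation}\label{eq:cover}
\|f-f(x)\|\ge t'\text{ on }\partial B(x,t)\quad\Longrightarrow\quad f(B(x,t))\supset\{z:\|z-f(x)\|<t'\}.
\end{equation}

\section{Harmonic coordinates with linear error}\label{sec:harm}
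In sections \ref{sec:harm}--\ref{sec:chart} we fix
\begin{itemize}
\item the numbers $L=10^3$ and $R_0=200nL$;
\item a small $\eta>0$, to be chosen depending only on $n$, and $\epsilon\in(0,\eta)$ which is small depending on $n$ and $\eta$. The constants $C$ do not depend on $\eta$;
\item an $\RCD(-\epsilon,n)$ space $X$ and an $\epsilon$-flattening $\phi$ of $B(p,R_0)$.
\end{itemize}

The next proposition is a linear form of the harmonic approximation and of the lower volume bound in Colding's volume convergence \cite{Co}. Compare \cite[section 3]{BMS}, where the volume is estimated in terms of a given splitting map.

\begin{proposition}\label{prop:harm}
There is a harmonic map $u:B(p,16L)\to\R^n$ with $|u-\phi|\le C\epsilon$ such that, for all $x\in B(p,1)$ and all $i,j$,
\begin{gather}
\int_{B(p,4L)}\Big(\big|\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij}\big|+\big|E_xu_i-(u_i-u_i(x))\big|\Big)\le C\epsilon,\label{eq:top}\\
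\Hn(B(x,200))\ge(1-C\epsilon)\omega_n200^n.\label{eq:vol}
\end{gather}
\end{proposition}
\begin{proof}
We first reverse the Laplacian comparison, up to an error $O(\epsilon)$ in the function. Put $T=100nL$, and choose $2n$ points $p_j$ whose images under $\phi$ are $C\epsilon$-close to the points $\pm Te_i$. Let
\[
\psi(t)=t^2-2T^2(1+\tfrac1n)t,\qquad S=\frac1{2n}\sum_j\psi(\dist_{p_j}^2)-\dist_p^4 .
\]
On $B(p,20L)$, a Euclidean computation gives
\[
\frac1{2n}\sum_j\dist_{p_j}^2=\dist_p^2+T^2+O(\epsilon),\qquad
\frac1{2n}\sum_j\dist_{p_j}^4=(\dist_p^2+T^2)^2+\frac{4T^2}n\dist_p^2+O(\epsilon).
\]
Thus $S=\frac{4T^2}n\beta_p+\text{const}+O(\epsilon)$. On this ball $\dist_{p_j}^2\le(T+21L)^2\le T^2(1+\frac1n)$, so $\psi'(\dist_{p_j}^2)\le0$. The Laplacian comparison therefore yields
\[
\Delta S\ge\frac1{2n}\sum_j\big(8\dist_{p_j}^2+2n\psi'(\dist_{p_j}^2)\big)-(4n+8)\dist_p^2-C\epsilon\ge4T^2-C\epsilon .
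\]
Subtract the constant from $S$ and multiply by $(1+C\epsilon)n/(4T^2)$. We get a function $\underline\beta=\beta_p+O(\epsilon)$ on $B(p,20L)$ such that $\Delta\underline\beta\ge n$ and $\underline\beta-\beta_q$ is subharmonic for all $q\in B(p,3)$.

For $|a|\le2$ and any $q$ with $|\phi(q)-a|\le R_0\epsilon$, the function
\[
f_a=\underline\beta-\beta_q+|a|^2/2=a\cdot\phi+O(\epsilon)
\]
is subharmonic. Let $u_i$ be harmonic on $B(p,16L)$ with boundary values $f_{e_i}$. The comparison principle gives $f_{e_i}\le u_i\le-f_{-e_i}+C\epsilon$, whence $|u-\phi|\le C\epsilon$.

Put $v=a\cdot u$. The function $f_a-v$ is subharmonic and $O(\epsilon)$. Testing with a cut-off function shows that its Laplacian has mass $O(\epsilon)$ on $B(p,8L)$. Its harmonic replacement on that ball is $O(\epsilon)$, so Lemma \ref{lem:L1} and the elliptic estimate give $\int_{B(p,4L)}|\nabla(f_a-v)|\le C\epsilon$. Subtracting the case $(a,q)=(0,p)$, we obtain
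\begin{equation}\label{eq:gradq}
\int_{B(p,4L)}|\nabla\beta_q-(\nabla\beta_p-\nabla v)|\le C\epsilon .
\end{equation}
Now $|\nabla\beta_q|^2=2\beta_q=2\beta_p-2v+|a|^2+O(\epsilon)$, and all gradients in \eqref{eq:gradq} are bounded. Hence
\[
\int_{B(p,4L)}\big|(|\nabla v|^2-|a|^2)-2(E_pv-v)\big|\le C\epsilon .
\]
The first bracket is even in $a$ and the second is odd, so each is $O(\epsilon)$ in $L^1$. This proves \eqref{eq:top} for $x=p$. The general case follows from \eqref{eq:gradq} with $(a,q)=(\phi(x),x)$.

If $|a|=1$, then by the Bochner inequality $|\nabla v|^2-1+C\epsilon\underline\beta$ is subharmonic on $B(p,4L)$, and its $L^1$ norm is $O(\epsilon)$. Thus $|\nabla v|\le1+C\epsilon$ on $B(p,2L)$, and $u$ is $(1+C\epsilon)$-Lipschitz on $B(p,L/2)$. By Theorem \ref{thm:transf} and \eqref{eq:cover}, $u(B(x,200))$ contains a ball of radius $200-C\epsilon$. This gives \eqref{eq:vol}.
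\end{proof}

Let $V$ be the span of $u_1,\dots,u_n$, with the norm $|a\cdot u|_0=|a|$. Fix a smooth non-increasing function $\chi$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[2,\infty)$. Write $\chi_{x,r}=\chi(\beta_x/r^2)$ and $\chi'_{x,r}=\chi'(\beta_x/r^2)$. Both vanish outside $B(x,2r)$. For $x\in B(p,1)$ and $r\le1$ put
\[
Z_{x,r}=-\int\chi'_{x,r},\qquad \Av_{x,r}f=-Z_{x,r}^{-1}\int\chi'_{x,r}f,\qquad G_{x,r}(f,f')=\Av_{x,r}\langle\nabla f,\nabla f'\rangle,
\]
and $|v|_{x,r}=G_{x,r}(v)^{1/2}$ for $v\in V$. Note that $Z_{x,r}$ is comparable to $r^n$.

By Theorem \ref{thm:transf}, $G_{x,r}$ is positive definite on $V$. For $\xi\in\R^n$ define $\xi^{x,r}\in V$ by
\[
G_{x,r}(\xi^{x,r},a\cdot u)=a\cdot\xi,\quad\forall a\in\R^n.
\]
The dual scalar product on $\R^n$ is $h_{x,r}(\xi)=|\xi|_{x,r}^2:=G_{x,r}(\xi^{x,r})$.

\begin{lemma}\label{lem:norms}
Let $x\in B(p,1)$, $0<r\le R\le1$ and $v\in V$.
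\begin{enumerate}
\item $\intav_{B(x,200r)}\big||\nabla v|^2-|v|_{x,r}^2\big|\le\eta|v|_{x,r}^2$, and $v$ is $C|v|_{x,r}$-Lipschitz on $B(x,50r)$.
\item $C^{-1}|v|_{x,r}\le|v|_{x,R}\le C(R/r)^{1/32}|v|_{x,r}$, and $C^{-1}|v|_0\le|v|_{x,1}\le C|v|_0$.
\item $\big||u(y)-u(x)|_{x,r}-\dist(x,y)\big|\le\eta r$ for $y\in B(x,50r)$. If $x$ is regular, the error is $o(r)$ as $r\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Theorem \ref{thm:transf}, rescaled by $L$, on $B(x,200r)$. The components of $\tilde u$ are $G_{x,r}$-orthonormal up to $\Psi$. With the elliptic estimate this gives (1) and the first part of (3).

The first inequality in (2) follows from the Lipschitz bound at scale $R$. The second follows by iterating $|v|_{x,2r}\le(1+C\eta)|v|_{x,r}$, and the comparison with $|v|_0$ follows from \eqref{eq:top}.

If $x$ is regular, blow up a $G_{x,r}$-orthonormal basis of $V$ at $x$. By (1) and (2), every limit consists of harmonic functions on $\R^n$ of growth order at most $1+1/32$. They are therefore linear, and they are orthonormal by strong convergence. This completes the proof of (3).
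\end{proof}

\section{Oscillation of the Gram matrix}\label{sec:osc}
In this section and the next we also fix $\delta\in(0,C\epsilon]$ such that
\begin{equation}\label{eq:delta}
X\text{ is }\RCD(-\delta,n),\qquad\Hn(B(x,200))\ge(1-\delta)\omega_n200^n,\quad\forall x\in B(p,1).
\end{equation}
By \eqref{eq:vol}, the choice $\delta=C\epsilon$ is always possible. The points $x,y$ lie in $B(p,1)$, and the scales $r,r',R,s$ range over $\{1,2^{-1},2^{-2},\dots\}$. We say that $(y,r')$ is \emph{adjacent} to $(x,r)$ if $\dist(x,y)\le r$ and $r'\in\{r,r/2\}$.

\subsection{Defect and Bochner mass}
Define the \emph{defect}
\[
D_{x,r}=\epsilon r^{1/8}+\sum_R\min\{r/R,R/r\}^{1/8}R^{-n}|\sigma_x|(B(x,32R)).
\]
\begin{lemma}\label{lem:defect}
We have $D_{x,R}\le\max\{r/R,R/r\}^{1/8}D_{x,r}$ and $\sum_{r\le s}D_{x,r}\le C(\delta+\epsilon s^{1/8})$.
\end{lemma}
\begin{proof}
The first claim is immediate. By \eqref{eq:delta} and the Bishop and Bishop-Gromov inequalities, $I(t)=t^{-n}\int\chi_{x,t}$ is within $C\delta$ of its Euclidean value for all real $t\in(0,64]$. Integration by parts gives
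\[
-tI'(t)=t^{-n}\int\big(n\chi_{x,t}+2t^{-2}\beta_x\chi'_{x,t}\big)=t^{-n}\int\chi_{x,t}\,\di\sigma_x .
\]
Integrate this against $\di t/t$ and use $|\sigma_x|\le\sigma_x+C\delta\dist_x^2\Hn$. We get $\sum_RR^{-n}|\sigma_x|(B(x,32R))\le C\delta$, which implies the second claim.
\end{proof}

The next lemma is a version of the sharp Poisson regularization of \cite{CJN}.
\begin{lemma}\label{lem:poisson}
Let $b=b_{x,r}$ solve $\Delta b=n$ with $b-\beta_x\in H_0^{1,2}(B(x,32r))$. Then $b$ is $Cr$-Lipschitz on $B(x,24r)$, and
\[
\intav_{B(x,32r)}|\nabla(b-\beta_x)|\le CrD_{x,r},\qquad\gamma(b)(B(x,16r))\le Cr^nD_{x,r}.
\]
\end{lemma}
\begin{proof}
Lemma \ref{lem:L1} gives the first inequality and $\intav_{B(x,32r)}|b-\beta_x|\le Cr^2D_{x,r}$. The Lipschitz bound follows. Since $|\nabla\beta_x|^2=2\beta_x$, the function $w=\frac12|\nabla b|^2-b$ satisfies $\intav_{B(x,24r)}|w|\le Cr^2D_{x,r}$. Now test $\gamma(b)=\Delta w+\delta|\nabla b|^2\Hn$ with a cut-off function, and note that $\delta r^2\le CD_{x,r}$.
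\end{proof}

For harmonic functions define the \emph{Bochner mass}
\[
\mu_{x,r}(f,f')=r^2Z_{x,r}^{-1}\int\chi_{x,r}\,\di\gamma(f,f').
\]
For $v\in V$ define its maximal function
\[
Q_{x,r}(v)=\max\Big\{\epsilon r^{1/2}|v|_0^2,\ \max_{R\ge r}(r/R)^{1/2}\mu_{x,R}(v)\Big\}.
\]
Then $Q_{x,r}^{1/2}$ is a norm on $V$, and for $R\ge r$
\begin{equation}\label{eq:Q}
\begin{gathered}
Q_{x,R}\le(R/r)^{1/2}Q_{x,r},\qquad r^{2-n}\gamma(v)(B(x,8r))\le CQ_{x,r}(v),\\
Q_{x,r}(v)\le C\eta|v|_{x,r}^2 .
\end{gathered}
\end{equation}
The first inequality is clear. For the second use $\mu_{x,8r}$ if $8r\le1$, and otherwise \eqref{eq:top} with a cut-off function. For the third, Lemma \ref{lem:norms}(1) and a cut-off function give $\mu_{x,R}(v)\le C\eta|v|^2_{x,R}$, and we apply Lemma \ref{lem:norms}(2).

The first two inequalities show that $Q_{y,r'}$ and $Q_{x,r}$ are comparable for adjacent pairs. The same is true of $G_{y,r'}$ and $G_{x,r}$ on $V$, by Lemma \ref{lem:norms}(1).

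We will use the following Campanato type iteration twice.
\begin{lemma}\label{lem:camp}
Let $\mathcal A_0=\R$, $\mathcal A_1=\R+V$ and $m\in\{0,1\}$. Let $f\in L^1(B(x,8))$, and suppose that for each $r$ there is a harmonic function $f_r$ on $B(x,8r)$ with $r^{-m}\intav_{B(x,8r)}|f-f_r|\le a_r$. Then $\kappa_r=\inf_{w\in\mathcal A_m}r^{-m}\intav_{B(x,8r)}|f-w|$ satisfies
\[
\kappa_r\le Cr^{3/4}\kappa_1+C\sum_{R\ge r}(r/R)^{3/4}a_R .
\]
\end{lemma}
\begin{proof}
Fix a dyadic $\theta\le1/4$. If $\epsilon$ is small depending on $\theta$, then every harmonic function $\hat f$ on $B(x,8r)$ satisfies
\[
\inf_{w\in\mathcal A_m}\intav_{B(x,8\theta r)}|\hat f-w|\le C\theta^{m+1}\intav_{B(x,8r)}|\hat f|,
\]
with $C$ independent of $\theta$. For $m=0$ this is the Lipschitz estimate. For $m=1$ it follows by compactness from Taylor's formula in $\R^n$. Indeed, as $\epsilon\to0$ the rescaled balls converge to a Euclidean ball, and by Theorem \ref{thm:transf} a normalized basis of $V$ converges to Euclidean coordinates.

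Applying this to $f_r-w$, $w\in\mathcal A_m$, gives $\kappa_{\theta r}\le C\theta\kappa_r+C(n,\theta)a_r$. Choose $\theta=\theta(n)$ with $C\theta\le\theta^{3/4}$ and iterate. The intermediate scales are covered by $\kappa_{r/2}\le C\kappa_r$.
\end{proof}

\begin{lemma}\label{lem:osc}
If $(y,r')$ is adjacent to $(x,r)$, then for all $v,w\in V$
\[
|G_{y,r'}(v,w)-G_{x,r}(v,w)|\le C\sqrt{Q_{x,r}(v)Q_{x,r}(w)} .
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:camp} with $m=0$ to $f=|\nabla v|^2$ and its harmonic replacements. By Lemma \ref{lem:L1} and \eqref{eq:Q}, for $R\ge r$ we may take
\[
a_R=CQ_{x,R}(v)+C\delta R^2|v|_0^2\le C(R/r)^{1/2}Q_{x,r}(v).
\]
Also $\kappa_1\le C\epsilon|v|_0^2$ by \eqref{eq:top}. Hence $\kappa_r\le CQ_{x,r}(v)$. This gives the claim for $w=v$, and we polarize.
\end{proof}

\subsection{The radial derivative}
Put $\Err_{x,r}(v)=\sqrt{D_{x,r}Q_{x,r}(v)}+D_{x,r}|v|_{x,r}$. For a smooth function $\omega$ on $\R$, the chain rule reads
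\begin{equation}\label{eq:chain}
\Delta\,\omega(\beta_x)=\big(2\beta_x\omega''(\beta_x)+n\omega'(\beta_x)\big)\Hn-\omega'(\beta_x)\sigma_x .
\end{equation}

\begin{lemma}\label{lem:radial}
For every $v\in V$ we have
\begin{equation}\label{eq:mean}
\Av_{x,r}E_xv=0,\qquad|\Av_{x,r}v-v(x)|\le CrD_{x,r}|v|_{x,r}.
\end{equation}
Moreover there is an element $\Lambda_{x,r}v\in V$ with $|\Lambda_{x,r}v|_{x,r}\le C|v|_{x,r}$ such that $w=v+\Lambda_{x,r}v$ satisfies
\begin{equation}\label{eq:radial}
\intav_{B(x,8r)}|E_xv-(w-w(x))|\le Cr\Err_{x,r}(v).
\end{equation}
\end{lemma}
\begin{proof}
The first identity says $\int\langle\nabla\chi_{x,r},\nabla v\rangle=0$. Next, for real $t\in(0,r]$, test \eqref{eq:chain} for $\omega=\chi(\cdot/t^2)$ with the harmonic function $v-v(x)$. This gives
\[
\frac{\di}{\di t}\Big(t^{-n}\int\chi'_{x,t}(v-v(x))\Big)=-t^{-n-1}\int\chi'_{x,t}(v-v(x))\,\di\sigma_x .
\]
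The right side is bounded by $C(r/t)^{1/8}D_{x,r}|v|_{x,r}$. Integration over $(0,r)$ proves \eqref{eq:mean}.

Let $b=b_{x,r}$. Since $\Delta\langle\nabla b,\nabla v\rangle=2\gamma(b,v)-2\delta\langle\nabla b,\nabla v\rangle\Hn$, the Cauchy-Schwarz inequality for $\gamma$, Lemma \ref{lem:poisson} and \eqref{eq:Q} give
\[
r^{1-n}|\Delta\langle\nabla b,\nabla v\rangle|(B(x,8r))+r^{-1}\intav_{B(x,8r)}|E_xv-\langle\nabla b,\nabla v\rangle|\le C\Err_{x,r}(v).
\]
By Lemma \ref{lem:L1}, we can apply Lemma \ref{lem:camp} to $f=E_xv$ with $m=1$ and $a_r=C\Err_{x,r}(v)$. For $R\ge r$, Lemmas \ref{lem:norms}(2) and \ref{lem:defect} and \eqref{eq:Q} give $\Err_{x,R}\le C(R/r)^{5/16}\Err_{x,r}$. By \eqref{eq:top} we have $r^{3/4}\kappa_1\le C\epsilon r^{3/4}|v|_0\le C\Err_{x,r}(v)$. So there are $c_0\in\R$ and $w\in V$ with
\[
\intav_{B(x,8r)}|E_xv-c_0-w|\le Cr\Err_{x,r}(v).
\]
Since $|E_xv|\le Cr|v|_{x,r}$ on this ball, the elliptic estimate gives $|w|_{x,r}\le C|v|_{x,r}$. Applying $\Av_{x,r}$ and using \eqref{eq:mean}, we find $|c_0+w(x)|\le Cr\Err_{x,r}(v)$.
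\end{proof}

We fix one choice of each $\Lambda_{x,r}v$. Linearity in $v$ will not be needed.

\begin{lemma}\label{lem:identity}
Let $v\in V$, let $f$ be harmonic and Lipschitz on $B(x,3r)$, and let $r'\in\{r,r/2\}$. Then
\begin{equation}\label{eq:identity}
|\mu_{x,r'}(v,f)-G_{x,r'}(\Lambda_{x,r}v,f)|\le C\Err_{x,r}(v)\Lip f .
\end{equation}
In particular
\begin{equation}\label{eq:Lambda}
|\Lambda_{x,r}v|_{x,r}\le C\sqrt{\eta Q_{x,r}(v)}+C\Err_{x,r}(v).
\end{equation}
\end{lemma}
\begin{proof}
Rescale so that $r'=1$, and assume $f(x)=0$ and $\Lip f=1$. Write $\beta=\beta_x$ and $\Err=\Err_{x,r}(v)$, and let $w$ be as in \eqref{eq:radial}. The function $\chi$ and its derivatives are evaluated at $\beta$. Put
\[
\zeta=2\beta\chi''+n\chi',\qquad\psi=2\beta\chi'''+n\chi'',\qquad\text{so that}\quad\nabla\zeta=(\psi+2\chi'')\nabla\beta .
\]
Test \eqref{eq:chain} for $\omega=\chi'$ with $f\cdot(w-w(x))$, whose Laplacian is $2\langle\nabla w,\nabla f\rangle$. We get
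\begin{equation}\label{eq:id1}
\int\psi f\,(w-w(x))=2\int\chi'\langle\nabla w,\nabla f\rangle+O(\Err).
\end{equation}
Next test \eqref{eq:chain} for $\omega=\chi$ with $\langle\nabla v,\nabla f\rangle$. This function is bounded and Sobolev, so we may approximate it by Lipschitz functions with the same bound. We get the first line below, and the other two follow by integrating by parts with $\Delta v=0$:
\begin{align*}
\int\chi\,\di\Delta\langle\nabla v,\nabla f\rangle
&=\int\zeta\langle\nabla v,\nabla f\rangle+O(\Err)\\
&=-\int(\psi+2\chi'')fE_xv+O(\Err)\\
&=-\int\psi fE_xv+2\int\chi'\langle\nabla v,\nabla f\rangle+O(\Err).
\end{align*}
By \eqref{eq:radial} and \eqref{eq:id1}, the last line equals $-2\int\chi'\langle\nabla(w-v),\nabla f\rangle+O(\Err)$. The term of $\gamma$ containing $\delta$ contributes $O(\Err)$ as well, so \eqref{eq:identity} follows.

For \eqref{eq:Lambda} take $r'=r$ and $f=\Lambda_{x,r}v$, and use $|\mu_{x,r}(v,f)|\le C\sqrt{\eta Q_{x,r}(v)}\,|f|_{x,r}$.
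\end{proof}

\subsection{The two-point estimate}
We first show that larger scales dominate the maximal function only at the cost of the defect.
\begin{lemma}\label{lem:max}
For all $v\in V$ we have $Q_{x,r}(v)\le\mu_{x,r}(v)+CD_{x,r}|v|_{x,r}^2$.
\end{lemma}
\begin{proof}
We omit $x$ from the notation. By Lemma \ref{lem:norms}(2), $\epsilon r^{1/2}|v|_0^2\le CD_r|v|_r^2$. So we may assume that $Q_r(v)=(r/R)^{1/2}\mu_R(v)$ for some $R\ge2r$. By maximality,
\[
Q:=Q_R(v)=\mu_R(v),\qquad\mu_{R/2}(v)\le2^{-1/2}Q .
\]
Apply \eqref{eq:identity} with $f=v$ at the scales $R$ and $R/2$, and then Lemma \ref{lem:osc}, \eqref{eq:Q} and \eqref{eq:Lambda}:
\begin{align*}
(1-2^{-1/2})Q&\le|(G_R-G_{R/2})(\Lambda_Rv,v)|+C\Err_R(v)|v|_R\\
&\le C\sqrt{\eta Q}\,|\Lambda_Rv|_R+C\Err_R(v)|v|_R\\
&\le C\eta Q+C\sqrt{D_RQ}\,|v|_R+CD_R|v|_R^2 .
\end{align*}
For small $\eta$ this gives $Q\le CD_R|v|_R^2$. Hence $Q_r(v)\le C(r/R)^{1/2-1/8-1/16}D_r|v|_r^2$.
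\end{proof}

\begin{proposition}[Two-point estimate]\label{prop:two}
Let $\dist(x,y)\le r$ and $\xi=u(y)-u(x)$. Then
\[
Q_{x,r}(\xi^{x,r})\le Cr^2(D_{x,r}+D_{y,r}).
\]
\end{proposition}
\begin{proof}
We omit $r$ from the subscripts. Put $v=\xi^{x,r}/r$, $Q=Q_x(v)$ and $D=D_x+D_y$. Then $|v|_x\le2$ and
\[
G_x(v,w)=(w(y)-w(x))/r,\quad\forall w\in V.
\]
By Lemma \ref{lem:poisson}, the function $\ell=(b_x-b_y)/r$ is harmonic and $C$-Lipschitz on $B(x,8r)$, and $\mu_x(\ell)\le CD$.

We compare $\ell$ with $v$. Let $f\in V$ with $|f|_x=1$, and let $w=f+\Lambda_yf$. Lemma \ref{lem:poisson}, \eqref{eq:mean} at $x$ and \eqref{eq:radial} at $y$ give
\begin{align*}
G_x(\ell,f)&=r^{-1}\Av_x(E_xf-E_yf)+O(D)\\
&=r^{-1}(w(y)-w(x))+O(\sqrt D)=G_x(v,f)+G_x(v,\Lambda_yf)+O(\sqrt D).
\end{align*}
By Lemma \ref{lem:osc} and \eqref{eq:identity} at $y$,
\[
|G_x(v,\Lambda_yf)|\le|G_y(\Lambda_yf,v)|+C\sqrt{\eta Q}\le|\mu_y(f,v)|+C\sqrt D+C\sqrt{\eta Q}.
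\]
Since $|\mu_y(f,v)|\le C\sqrt{\eta Q}$, we conclude that
\[
|G_x(\ell-v,f)|\le C(\sqrt{\eta Q}+\sqrt D)|f|_x,\quad\forall f\in V.
\]
Take $f=\Lambda_xv$, which satisfies $|f|_x\le C(\sqrt{\eta Q}+\sqrt D)$ by \eqref{eq:Lambda}. Then \eqref{eq:identity}, applied to the harmonic function $\ell-v$, yields
\[
|\mu_x(v,\ell-v)|\le C(\eta Q+\sqrt{DQ}+D).
\]
Also $|\mu_x(v,\ell)|\le C\sqrt{DQ}$. Thus Lemma \ref{lem:max} gives
\[
Q\le\mu_x(v)+CD\le C(\eta Q+\sqrt{DQ}+D).
\]
For small $\eta$ it follows that $Q\le CD$.
\end{proof}

\section{Almost isometric charts}\label{sec:chart}
In this section we fix in addition
\begin{itemize}
\item a dyadic number $s\le2^{-4}$, the ball $U=B(p,s)$ and the scales $r_k=2^{-k}s$, $k\ge0$;
\item the number $\lambda=\delta+\epsilon s^{1/8}$, which is at most $C\epsilon$.
\end{itemize}
Our goal is the following.
\begin{proposition}\label{prop:chart}
There is a $(1+C\lambda)$-bi-Lipschitz map $F$ from $B(p,s/8)$ onto an open subset of $\R^n$. If $s=2^{-4}$, then also $|F-\phi|\le C\epsilon$.
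\end{proposition}
Theorem \ref{thm:local} follows by multiplying the distance by $R_0$ and taking $s=2^{-4}$ and $\delta=C\epsilon$.

\subsection{The estimates in coordinates}
We identify $B(p,1)$ with its image under $u$, so that $y-x$ means $u(y)-u(x)$. A subscript $k$ stands for $r_k$. Define two more norms on $\R^n$ by
\[
[\xi]_{x,r}=Q_{x,r}(\xi^{x,r})^{1/2},\qquad\|\xi\|_{x,r}=[\xi]_{x,r}+D_{x,r}^{1/2}|\xi|_{x,r}.
\]
\begin{lemma}\label{lem:dual}
Let $x,y\in U$ with $\dist(x,y)\le16r_k$, let $l\in\{k,k+1\}$ and let $j\le k$. Then $[\cdot]_{y,l}$ is comparable to $[\cdot]_{x,k}$, $|\cdot|_{y,l}$ is comparable to $|\cdot|_{x,k}$, and
\begin{gather}
|h_{y,l}(\xi)-h_{x,k}(\xi)|\le C\|\xi\|_{x,k}^2,\label{eq:A1}\\
|\xi|_{x,j}\le C|\xi|_{x,k},\qquad\|\xi\|_{x,j}\le C2^{(k-j)/3}\|\xi\|_{x,k},\label{eq:A2}\\
\|y-x\|_{x,k}\le Cr_k(D_{x,k}+D_{y,k})^{1/2},\label{eq:A3}\\
\sum_{i\ge0}D_{x,i}\le C\lambda,\qquad\|\xi\|_{x,k}\le C\sqrt\lambda\,|\xi|_{x,k}.\label{eq:A4}
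\end{gather}
\end{lemma}
\begin{proof}
Suppose first that $(y,r')$ is adjacent to $(x,r)$. Write $G=G_{x,r}$, $G'=G_{y,r'}$, $v=\xi^{x,r}$ and $v'=\xi^{y,r'}$. Then for $f\in V$
\[
G'(v'-v,f)=(G-G')(v,f),\qquad h_{y,r'}(\xi)-h_{x,r}(\xi)=(G-G')(v,v').
\]
By Lemma \ref{lem:osc} and \eqref{eq:Q}, the first identity gives $Q_{x,r}(v'-v)^{1/2}\le C\eta[\xi]_{x,r}$. So $[\xi]_{y,r'}$ and $[\xi]_{x,r}$ are comparable, and the second identity gives $|h_{y,r'}(\xi)-h_{x,r}(\xi)|\le C[\xi]_{x,r}^2$. Passing through the scale $16r_k$ in boundedly many adjacent steps, we obtain the comparisons and \eqref{eq:A1}. In the same way \eqref{eq:A3} follows from Proposition \ref{prop:two} at the scale $16r_k$.

For $(y,r')=(x,r/2)$, the bound on $v'-v$ and \eqref{eq:Q} give $(1-C\eta)[\xi]_{x,r}\le2^{1/4}[\xi]_{x,r/2}$. Thus $[\xi]_{x,r}\le2^{1/3}[\xi]_{x,r/2}$. With Lemmas \ref{lem:norms}(2) and \ref{lem:defect} this proves \eqref{eq:A2}.

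The first part of \eqref{eq:A4} is Lemma \ref{lem:defect}. By \eqref{eq:cover} and Lemma \ref{lem:norms}(3), each $\xi$ with $|\xi|_{x,k}=r_k/2$ equals $z-x$ for some $z\in B(x,r_k)$. So the second part follows from Proposition \ref{prop:two}.
\end{proof}

For each $k$ take a maximal $r_k$-separated set $\{x_a\}_{a\in I_k}$ in $U$, choosing $\{p\}$ for $k=0$. Put $B_a=U\cap B(x_a,4r_k)$. These sets have bounded overlap.

Let $\psi_a$ be a standard bump function on $\R^n$, equal to $1$ on $\{|z-x_a|_{x_a,k}\le2r_k\}$ and supported in $\{|z-x_a|_{x_a,k}\le3r_k\}$. By Lemma \ref{lem:norms}(3) and \eqref{eq:cover}, it equals $1$ on $B(x_a,r_k)$ and its support lies in $B(x_a,4r_k)$. Order $I_k$ and put $\zeta_a=\psi_a\prod_{a'<a}(1-\psi_{a'})$. Then $\sum_{a\in I_k}\zeta_a=1$ on $U$. For any $x\in B_a$, the derivatives of $\zeta_a$ of order $m\le3$, measured with $|\cdot|_{x,k}$, are bounded by $Cr_k^{-m}$ on all of $\R^n$.

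Choose a \emph{center} $c_a\in B_a$ with $D_{c_a,k}\le2\inf_{x\in B_a}D_{x,k}$. By Lemmas \ref{lem:defect} and \ref{lem:dual}, for $a\in I_k\cup I_{k+1}$ and $x\in B_a$ we have
\begin{equation}\label{eq:center}
\|\xi\|_{c_a,k}\le C\|\xi\|_{x,k},\qquad\|x-c_a\|_{x,k}\le Cr_kD_{x,k}^{1/2}.
\end{equation}

\subsection{The iteration}
We define smooth maps $F_j:\R^n\to\R^n$ and quadratic forms $e_j(x)$, $x\in U$, by induction. The form $e_j$ is the quadratic error of step $j$. In order to cancel it later, we aim at the modified metrics
\[
\tilde h_k(x)=h_{x,k}-\sum_{0\le j\le k-2}e_j(x).
\]
Let $F_0$ be the positive symmetric linear map with $|F_0\xi|^2=h_{c_a,0}(\xi)$, where $I_0=\{a\}$.

Suppose that $F_j$ and $e_0,\dots,e_{j-1}$ are defined, and that $\di F_j$ is invertible on $U$. For each pair $(a,b)\in I_{j+1}\times I_j$ with $B_a\cap B_b\ne\emptyset$ put
\begin{gather*}
H_{ab}=\tilde h_{j+1}(c_a)-\tilde h_j(c_b),\qquad q_{ab}(z)=\tfrac12H_{ab}(z-c_a),\qquad\zeta_{ab}=\zeta_a\zeta_b,\\
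\alpha_{ab}=\zeta_{ab}\,\di q_{ab}-q_{ab}\,\di\zeta_{ab},\qquad W_{ab}=\tfrac12\big(\di F_j(c_a)\big)^{-T}\alpha_{ab}.
\end{gather*}
Let $W_j=\sum_{a,b}W_{ab}$ and $F_{j+1}=F_j+W_j$. Dropping the indices, for $\xi,\nu\in\R^n$ we have at a point $z$
\begin{equation}\label{eq:dalpha}
(\partial_\xi\alpha)(\nu)=\zeta H(\xi,\nu)+\partial_\xi\zeta\,H(z-c,\nu)-\partial_\nu\zeta\,H(z-c,\xi)-\tfrac12\partial_\xi\partial_\nu\zeta\,H(z-c,z-c).
\end{equation}
The two middle terms cancel when $\nu=\xi$. Therefore, on $U$,
\[
|\partial_\xi F_{j+1}|^2-|\partial_\xi F_j|^2=\sum_{a,b}\zeta_{ab}H_{ab}(\xi)+P_j(\xi)+e_j(\xi),
\]
where we define
\[
P_j(\xi)=-\sum_{a,b}q_{ab}\,\partial_\xi^2\zeta_{ab},\qquad
e_j(\xi)=2\sum_{a,b}\big\langle\partial_\xi F_j-\partial_\xi F_j(c_a),\partial_\xi W_{ab}\big\rangle+|\partial_\xi W_j|^2 .
\]
The sums $\sum\zeta_{ab}H_{ab}$ telescope in $j$. So for $x\in U$
\begin{equation}\label{eq:tele}
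F_k^*g_{\R^n}(x)=h_{x,k}+\sum_{b\in I_k}\zeta_b(x)\big(\tilde h_k(c_b)-\tilde h_k(x)\big)+e_{k-1}(x)+\sum_{j<k}P_j(x),
\end{equation}
with $e_{-1}=0$.

For a constant $\Gamma\ge1$, consider the condition
\[
(*_j)\qquad
\begin{cases}
\frac12h_{x,j}\le F_j^*g_{\R^n}(x)\le2h_{x,j}&\text{for }x\in U,\\[2pt]
|H_{ab}(\xi)|\le\Gamma\|\xi\|_{x,j}^2&\text{for }(a,b)\in I_{j+1}\times I_j,\ x\in B_a\cap B_b .
\end{cases}
\]
Until $\Gamma$ is fixed, the constants $C$ do not depend on it.

\begin{lemma}\label{lem:step}
Assume $(*_i)$ for all $i\le j$. Then for $x\in U$
\begin{equation}\label{eq:sup}
\begin{gathered}
|W_j(x)|\le C\Gamma\lambda r_j,\qquad|P_j(x)(\xi)|\le C\Gamma D_{x,j}|\xi|_{x,j}^2,\\
|e_j(x)(\xi)|\le C\Gamma^2\lambda\|\xi\|_{x,j}^2 .
\end{gathered}
\end{equation}
If moreover $k\ge j$, $y\in U$ and $\dist(x,y)\le16r_k$, then
\begin{equation}\label{eq:ediff}
|e_j(x)(\xi)-e_j(y)(\xi)|\le C\Gamma^2\lambda\,2^{-(k-j)/3}\big(\|\xi\|_{x,k}+\|\xi\|_{y,k}\big)^2 .
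\end{equation}
\end{lemma}
\begin{proof}
Only boundedly many pairs $(a,b)$ contribute at each point. Let $x\in\supp\zeta_{ab}$. By $(*_j)$, we have $|H_{ab}(\xi,\nu)|\le2\Gamma\|\xi\|_{x,j}\|\nu\|_{x,j}$, and $|\partial_\xi W_{ab}|$ is at most $C$ times the supremum of \eqref{eq:dalpha} over $|\nu|_{x,j}=1$. Thus \eqref{eq:center} and \eqref{eq:A4} give the first two bounds in \eqref{eq:sup}, and
\begin{equation}\label{eq:dW}
|\partial_\xi W_{ab}(x)|\le C\Gamma\sqrt\lambda\,\|\xi\|_{x,j}.
\end{equation}

Now let $k,y$ be as in the statement. Put
\[
t=2^{j-k},\qquad D=D_{x,k}+D_{y,k},\qquad\|\xi\|=\|\xi\|_{x,k}+\|\xi\|_{y,k}.
\]
We claim that
\begin{equation}\label{eq:dWdiff}
|\partial_\xi W_{ab}(x)-\partial_\xi W_{ab}(y)|\le C\Gamma\sqrt\lambda\,t^{2/3}\|\xi\| .
\end{equation}
By symmetry we may assume $x\in\supp\zeta_{ab}$. Let $|\nu|_{x,j}=1$. By \eqref{eq:A2}--\eqref{eq:center},
\begin{gather*}
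\|\nu\|_{x,j}\le C\sqrt\lambda,\qquad\|\xi\|_{x,j}\le Ct^{-1/3}\|\xi\|,\qquad\sqrt D\,|\xi|_{x,j}\le C\|\xi\|,\\
\|x-c_a\|_{x,j}+\|y-c_a\|_{x,j}+t^{-1}\|x-y\|_{x,j}\le Cr_j\min\{\sqrt\lambda,\,t^{-1/3}\sqrt D\}.
\end{gather*}
Also $|x-y|_{x,j}\le Ctr_j$. Hence the derivatives of $\zeta_{ab}$ of order $m\le2$, which are bounded by $Cr_j^{-m}$, differ at $x$ and $y$ by at most $Ctr_j^{-m}$. These bounds show that each of the four terms of \eqref{eq:dalpha} is at most $C\Gamma\sqrt\lambda\,t^{-1/3}\|\xi\|$ at $z=x$. They also show that replacing $x$ by $y$, one factor at a time, changes each term by at most $Ct$ times this bound. This proves \eqref{eq:dWdiff}.

The same estimate holds at each level $i<j$, with $t$ replaced by $2^{i-k}$. Since $F_0$ is linear, summation gives
\begin{equation}\label{eq:dFdiff}
|\partial_\xi F_j(x)-\partial_\xi F_j(y)|\le C\Gamma\sqrt\lambda\,t^{2/3}\|\xi\| .
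\end{equation}
Taking $k=j$ and $y=c_a$, and using \eqref{eq:center}, we get
\begin{equation}\label{eq:dFc}
|\partial_\xi F_j(x)-\partial_\xi F_j(c_a)|\le C\Gamma\sqrt\lambda\,\|\xi\|_{x,j},\quad\forall x\in B_a .
\end{equation}
The last bound in \eqref{eq:sup} follows from \eqref{eq:dW} and \eqref{eq:dFc}.

For \eqref{eq:ediff}, consider a term of the sum defining $e_j$ with, say, $x\in\supp\zeta_{ab}$. The difference of its values at $x$ and $y$ is
\[
\big\langle\partial_\xi F_j(x)-\partial_\xi F_j(c_a),\partial_\xi W_{ab}(x)-\partial_\xi W_{ab}(y)\big\rangle+\big\langle\partial_\xi F_j(x)-\partial_\xi F_j(y),\partial_\xi W_{ab}(y)\big\rangle .
\]
By \eqref{eq:dW}--\eqref{eq:dFc} and \eqref{eq:A2}, its absolute value is at most $C\Gamma^2\lambda\,t^{2/3-1/3}\|\xi\|^2$. The term $|\partial_\xi W_j|^2$ is estimated in the same way.
\end{proof}

\begin{lemma}\label{lem:induct}
There is $\Gamma=\Gamma(n)$ such that $(*_k)$ holds for all $k$. Moreover
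\begin{equation}\label{eq:metric}
(1-C\lambda)h_{x,k}\le F_k^*g_{\R^n}(x)\le(1+C\lambda)h_{x,k},\quad\forall x\in U .
\end{equation}
\end{lemma}
\begin{proof}
Assume $(*_j)$ for all $j<k$, which is no assumption if $k=0$. Let $\dist(x,y)\le16r_k$ and $l\in\{k,k+1\}$. Use \eqref{eq:A1}, sum \eqref{eq:ediff} over $j\le k-2$, and bound $e_{k-1}$ by \eqref{eq:sup}. This gives
\begin{equation}\label{eq:htilde}
|\tilde h_l(y)(\xi)-\tilde h_k(x)(\xi)|\le C(1+\Gamma^2\lambda)\big(\|\xi\|_{x,k}+\|\xi\|_{y,k}\big)^2 .
\end{equation}
If $(a,b)\in I_{k+1}\times I_k$ and $x\in B_a\cap B_b$, then $\dist(c_a,c_b)\le12r_k$. So \eqref{eq:htilde} and \eqref{eq:center} give
\[
|H_{ab}(\xi)|\le C_1(1+\Gamma^2\lambda)\|\xi\|_{x,k}^2,\qquad C_1=C_1(n)\ge1.
\]
Fix $\Gamma=2C_1$, and let $\epsilon$ be so small that $\Gamma^2\lambda\le1$. Then the second half of $(*_k)$ holds.

Next, by \eqref{eq:htilde}, \eqref{eq:sup} and \eqref{eq:A4}, the second and third terms on the right of \eqref{eq:tele} are bounded by $C\lambda h_{x,k}$. By \eqref{eq:sup} and \eqref{eq:A2}, the last term is bounded by $C\sum_jD_{x,j}h_{x,k}\le C\lambda h_{x,k}$. This proves \eqref{eq:metric}, and hence the first half of $(*_k)$.
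\end{proof}

\subsection{Passing to the limit}
\begin{proof}[Proof of Proposition \ref{prop:chart}]
By \eqref{eq:sup}, $F_k$ converges on $U$ to a map $F$ with $|F-F_k|\le C\lambda r_k$. Given distinct $x,y\in U$, choose $k$ with $r_k<\dist(x,y)\le2r_k$.

At each level $j<k$, only boundedly many $W_{ab}$ have $x$ or $y$ in their support. For these, $|H_{ab}(\xi)|\le C\lambda|\xi|^2_{x,j}$. So their second derivatives, measured with $|\cdot|_{x,j}$, are bounded by $C\lambda/r_j$ on $\R^n$. As $|y-x|_{x,j}\le Cr_k$, Taylor's formula gives
\[
|F_k(y)-F_k(x)-\di F_k(x)(y-x)|\le C\lambda\sum_{j<k}r_k^2/r_j\le C\lambda r_k .
\]
Together with \eqref{eq:metric} this yields
\[
\big||F(y)-F(x)|-|y-x|_{x,k}\big|\le C\lambda r_k .
\]
By Lemma \ref{lem:norms}(3), $F$ is $2$-bi-Lipschitz on $U$, and at every regular point $x\in U$
\begin{equation}\label{eq:inf}
\limsup_{y\to x}\Big|\frac{|F(y)-F(x)|}{\dist(x,y)}-1\Big|\le C\lambda .
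\end{equation}
Apply the Sobolev-to-Lipschitz property to $a\cdot F$ for unit vectors $a$. It shows that $F$ is $(1+C\lambda)$-Lipschitz on $B(p,s/4)$.

The map $F$ is open by invariance of domain. By \eqref{eq:cover}, $F(U)$ contains the Euclidean ball $B(F(p),s/4)$, which in turn contains $F(B(p,s/8))$. The image of the singular set is Lebesgue null. So by \eqref{eq:inf}, for each $z\in X$ the Lipschitz function $\dist_z\circ F^{-1}$ has gradient at most $1+C\lambda$ a.e.\ on this convex ball. Hence $F^{-1}$ is $(1+C\lambda)$-Lipschitz there.

If $s=2^{-4}$, then $F_0=\id+O(\epsilon)$ by \eqref{eq:top}. Thus $|F-u|\le C\epsilon$, and so $|F-\phi|\le C\epsilon$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:glue}}\label{sec:glue}
The transition maps of our charts may rotate at small scales, so we cannot simply average the charts. We use instead a classical mollification with variable radius (cf.\ \cite{TV}). Recall John's estimate \cite{Jo}: if $\tau\le1$, a $(1+\tau)$-bi-Lipschitz map from a ball of radius $\rho$ in $\R^n$ into $\R^n$ is within $C\tau\rho$ of an isometry. Fix a smooth radial probability density $\omega$ supported in $B(0,1/8)$.

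\begin{lemma}\label{lem:interp}
Let $A\subset\R^n$ and $\kappa\in(0,1]$. Let $T$ be a $(1+\tau)$-bi-Lipschitz map from the $\kappa$-neighborhood of $A$ to $\R^n$ with $|T-\id|\le\tau$. If $\tau\le\tau(n,\kappa)$, there is a $(1+C(n,\kappa)\tau)$-bi-Lipschitz map $\tilde T:\R^n\to\R^n$ with $\tilde T=T$ on $A$ and $|\tilde T-\id|\le\tau$.
\end{lemma}
\begin{proof}
If $A=\emptyset$, take the identity. Otherwise let $\rho$ be the distance from $A$, and on $\{\rho<\kappa/2\}$ put
\[
T'(z)=\int T(z+\rho(z)w)\,\omega(w)\,\di w .
\]
This operation preserves affine maps. In particular $|T'-\id|\le\tau$.

Let $\rho_0=\rho(z_0)\in(0,\kappa/2)$, and take an isometry $I$ with $|T-I|\le C\tau\rho_0$ on $B(z_0,\rho_0)$. For $z\in B(z_0,\rho_0/2)$ we have
\[
(T'-I)(z)=\int(T-I)(y)\,\rho(z)^{-n}\omega\Big(\frac{y-z}{\rho(z)}\Big)\di y .
\]
So $T'-I$ is $C\tau$-Lipschitz on that ball, and $|T'-T|\le C\tau\rho$ throughout $\{\rho<\kappa/2\}$. Use the first fact for pairs with $|z-z'|<\frac12\max\{\rho(z),\rho(z')\}$, and the second for all other pairs. It follows that $T'$ is $(1+C\tau)$-bi-Lipschitz.

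Put $\tilde T=\id+\zeta(\rho)(T'-\id)$, where the cut-off function $\zeta$ equals $1$ on $[0,\kappa/4]$ and $0$ on $[\kappa/3,\infty)$. The last display, with $\id$ in place of $I$, shows that $\tilde T-\id$ is $C(n,\kappa)\tau$-Lipschitz on $\{\rho\ge\kappa/8\}$. A pair at distance at most $\kappa/8$ lies in this set or in $\{\rho\le\kappa/4\}$, where $\tilde T=T'$. For the remaining pairs use $|\tilde T-\id|\le\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
Let $x\in X$, and let $\phi$ be an $\epsilon$-flattening of $B(\Phi(x),1)$. Then $\phi\circ\Phi$ is a $C\epsilon$-flattening of $B(x,1/2)$. Apply Theorem \ref{thm:local} to both maps, and rescale both spaces by a dimensional constant. We obtain $(1+C\epsilon)$-bi-Lipschitz open maps
\[
J_x:B(x,10)\to\R^n,\qquad J'_x:B(\Phi(x),20)\to\R^n,\qquad|J_x'\circ\Phi-J_x|\le C\epsilon,
\]
which send the centers to $0$. By \eqref{eq:cover} their images contain $B(0,8)$ and $B(0,15)$, respectively.

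We glue these charts in boundedly many steps, by the usual coloring argument (see for instance \cite{L}). Split a maximal $1$-separated subset of $X$ into $m=m(n)$ sets $S_1,\dots,S_m$, each of them $10$-separated. Let $O_j$ and $O_j'$ be the unions of the balls centered in $S_1\cup\dots\cup S_j$ of radii $2-j/m$ and $2-(j+1)/m$, respectively. Then $O_0=\emptyset$ and $O_m=X$. We construct $(1+C_j\epsilon)$-bi-Lipschitz maps $f_j:O_j\to Y$ within distance $C_j\epsilon$ of $\Phi$, where $C_j=C_j(n)$.

Suppose that $f_j$ is given, and let $x\in S_{j+1}$. Lemma \ref{lem:interp} applies with $\tau=O(\epsilon)$ to
\[
A=J_x(O_j'\cap B(x,4)),\qquad\kappa=1/(2m),\qquad T=J'_x\circ f_j\circ J_x^{-1}.
\]
The map $\tilde f_x=(J'_x)^{-1}\circ\tilde T\circ J_x$ on $B(x,4)$ is $(1+C\epsilon)$-bi-Lipschitz and $C\epsilon$-close to $\Phi$. It agrees with $f_j$ on $O_j'\cap B(x,4)$. Define $f_{j+1}$ to be $f_j$ on $O_j'$, and $\tilde f_x$ on $O_{j+1}\cap B(x,4)$ for each $x\in S_{j+1}$.

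Two points of $O_{j+1}$ at distance at most $1$ either both lie in $O_j'$ or both lie in one of these balls. For more distant points the bi-Lipschitz bound follows from the closeness to $\Phi$. This completes the induction.

Both spaces are closed connected topological $n$-manifolds. By invariance of domain the embedding $f_m:X\to Y$ is onto.
\end{proof}

\begin{proof}[Proof of (1) of Theorem \ref{thm:main}]
The space $X$ is bounded, hence compact. Put $r=\delta^{1/3}$ and divide both distances by $r$. Both spaces become $\RCD(-Cr^2,n)$, and $\Phi$ becomes an $r^2$-approximation. By the Rauch comparison theorem, normal coordinates are $Cr^2$-flattenings of the unit balls of the rescaled manifold. Apply Theorem \ref{thm:glue} with $\epsilon=Cr^2$ and scale back.
\end{proof}

\begin{proof}[Proof of (2) of Theorem \ref{thm:main}]
Let $F$ be the map from (1). Embed $M^n$ isometrically in a Euclidean space, and let $\pi$ be the nearest point projection onto it. For small $t$ the map
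\[
F^t(x)=\pi\Big(\int_{T_xX}F(\exp_x(tw))\,\omega(w)\,\di w\Big)
\]
is smooth, because the integral is given by a smooth kernel. It converges uniformly to $F$ as $t\to0$.

By John's estimate, in normal coordinates at $x$ and $F(x)$ the map $F$ is within $(C\delta^{2/3}+o(1))t$ of an isometry on $B(x,t)$, uniformly in $x$. Differentiating the kernel, we see that $\di F^t$ is everywhere within $C\delta^{2/3}+o(1)$ of a linear isometry. Thus $F^t$ is a covering map for small $t$. It is homotopic to a homeomorphism, so it is a diffeomorphism. The bounds on $\di F^t$ give \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of (3) of Theorem \ref{thm:main}]
For $\rho\in(0,1/2)$ consider the metric $\di t^2+f(t)^2\di\vartheta^2$ on the plane, where
\[
f(0)=0,\qquad f'(t)=1-\tfrac14(\rho^2-t^2)_+ .
\]
It has cone angle $2\pi(1-\rho^2/4)$ at the origin. Elsewhere it is $C^{1,1}$, with curvature $-f''/f\ge-2/3$. The map $(t,\vartheta)\mapsto(f(t),\vartheta)$ into the Euclidean plane is $1$-Lipschitz and is a local isometry on $\{t>\rho\}$. Its inverse is $(1+C\rho^2)$-Lipschitz.

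We may therefore replace a disc of radius $f(\rho)$ in the torus $(\R/4\mathbb Z)^2$ by $\{t\le\rho\}$. The result is an Alexandrov surface $\Sigma_\rho$ of curvature at least $-1$. Each minimizing segment of the torus is lengthened by at most $C\rho^3$. So $X_\rho=\Sigma_\rho\times(\R/4\mathbb Z)^{n-2}$ is an $\RCD(-1,n)$ space with a $\delta$-approximation to $M^n=(\R/4\mathbb Z)^n$, where $\delta=C\rho^3$.

A space which is $\Lambda$-bi-Lipschitz homeomorphic to a Riemannian $n$-manifold has volume density at least $\Lambda^{-2n}$ at every point. The space $X_\rho$ has points of density $1-\rho^2/4$. Hence $\Lambda\ge1+\rho^2/(8n)\ge1+c\delta^{2/3}$.
\end{proof}

\section{Volume pinching}\label{sec:vol}
We end with the proof of Theorem \ref{thm:volume}. Here the two parameters $\delta$ and $\epsilon$ of Proposition \ref{prop:chart} play different roles.

\begin{proof}[Proof of Theorem \ref{thm:volume}]
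Fix $\epsilon=\epsilon(n)$ for which Proposition \ref{prop:chart} holds, and a dyadic $s\le2^{-4}$ with $\epsilon s^{1/8}\le\delta$. Suppose that a rescaling of $X$ is $\RCD(-\delta,n)$ and satisfies
\begin{equation}\label{eq:pinch}
\Hn(B(x,t))\ge(1-\delta)\omega_nt^n,\quad\forall x\in B(p,1),\ \forall t\le2R_0 .
\end{equation}
If $\delta_0$ is small, then $B(p,R_0)$ is $\epsilon$-flat and \eqref{eq:delta} holds. Since $\lambda\le2\delta$, Proposition \ref{prop:chart} gives a $(1+C\delta)$-bi-Lipschitz chart on the rescaled ball $B(p,s/8)$.

In case (1) we may assume $K\le0$. At some radius the Bishop-Gromov ratio at $p$ exceeds $1-\delta$. The same then holds at nearby centers, and hence at all smaller radii. So \eqref{eq:pinch} holds after multiplying the distance by a large constant. This proves (1).

In case (2) the asymptotic volume ratio does not depend on the center, so \eqref{eq:pinch} holds for every rescaling. Thus every ball $B(p,R)$ has a $(1+C\delta)$-bi-Lipschitz chart sending $p$ to $0$. By the Arzel\`a-Ascoli theorem we get a $(1+C\delta)$-bi-Lipschitz map $X\to\R^n$. Its image is closed by completeness and open by invariance of domain, so it is all of $\R^n$.
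\end{proof}

\end{document}
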